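\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thintro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{deftn}[theo]{Definition}
\newtheorem{question}{Question}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\O{\mathcal O}\def\si{\mathfrak S}\def\fM{\mathfrak M}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\eps{\varepsilon}\def\phi{\varphi}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title{Torsion semi-stable representations come from geometry}
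\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a $p$-adic field, with $p$ odd. We prove that a finite Galois
module is a quotient of two lattices in a semi-stable representation with
Hodge--Tate weights in $[0,r]$ if and only if it is a quotient of two
lattices in the $r$-th \'etale cohomology of a projective variety of
dimension $r$ with semi-stable reduction. There is no restriction on $r$ or
on the ramification of $K$, and no twist is needed.
\end{abstract}

\tableofcontents

\section*{Introduction}

Throughout, $p$ is an odd prime and $K$ is a complete discretely valued
field of characteristic $0$ whose residue field $k$ is algebraic over
$\F_p$, for instance a finite extension of $\Q_p$. We write $\O_K$ for its
ring of integers, $e$ for its absolute ramification index and $G_K$ for its
absolute Galois group. Hodge--Tate weights are normalized so that
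$\Q_p(-1)$ has weight $1$, and $H^i(X)$ stands for
$H^i_{\text{\'et}}(X_{\bar K},\Q_p)$. A finite $\Z_p[G_K]$-module is
\emph{torsion semi-stable with weights in $[0,r]$} if it is a quotient
$L/L'$ of two stable lattices in a semi-stable representation with weights
in $[0,r]$.

These modules are usually studied through linear algebra, following
Fontaine--Laffaille, Breuil and Kisin. Caruso and Liu \cite{CL} placed their
restrictions to a Kummer tower in an abelian category of maximal objects.
They observed that the link with geometry, provided for $r=1$ by finite flat
group schemes, is missing for $r>1$, and they asked whether their objects can
be found in the cohomology of varieties \cite[Introduction and Question
3]{CL}. For $r=1$ the link is very strong. Raynaud proved that every finite
flat commutative group scheme over $\O_K$ embeds in an abelian scheme
\cite[3.1.1]{BBM}, so every torsion crystalline representation with weights
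in $[0,1]$ occurs in the $H^1$ of a curve. We prove a statement of this kind
in all weights.

\begin{thintro}\label{main}
For $r\geq0$ and a finite $\Z_p[G_K]$-module $T$, the following are
equivalent:
\begin{itemize}
\item[(i)] $T$ is torsion semi-stable with weights in $[0,r]$;
\item[(ii)] $T$ is a quotient of two stable lattices in $H^r(X)$, for some
projective strictly semi-stable $\O_K$-scheme $X$ of pure relative dimension
$r$.
\end{itemize}
Moreover $X$ can be defined by equations with algebraic coefficients.
\end{thintro}

We do not require $X$ to be geometrically connected. The implication
(ii)$\Rightarrow$(i) is Tsuji's comparison theorem \cite{Ts}. The point of the
converse is that the degree is exactly $r$; this is what makes the statement a
characterization. Liu \cite{Li} proved Fontaine's conjecture that a lattice is
semi-stable with weights in $[0,r]$ as soon as all its finite quotients are
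torsion semi-stable with weights in $[0,r]$. Combined with theorem \ref{main}
and lemma \ref{ann} below, this describes semi-stability without period rings.

\begin{thintro}
A $p$-adic representation of $G_K$ is semi-stable with weights in $[0,r]$ if
and only if it is killed by every element of $\Z_p[[G_K]]$ that kills $H^r(X)$
for all $X$ as in theorem \ref{main}.
\end{thintro}

For $r\geq2$ one cannot prove theorem \ref{main} by deforming a variety, since
Griffiths transversality restricts the motion of its Hodge filtration. The
theorem says that this restriction leaves no trace on the class of torsion
subquotients. Density theorems that use automorphic forms, such as \cite{HS},
are of another nature: they concern regular weights and allow non-trivial
inertial types.

The article is organized as follows. Section \ref{s1} introduces the category
$\cC_r$ of limits of geometric representations. Section \ref{s2} sets up a
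logarithmic version of the $F$-gauges of Fontaine--Jannsen, Drinfeld and
Bhatt--Lurie \cite{Bh}, starting from the classification of semi-stable
lattices by Du and Liu \cite{DL}. In section \ref{s3} we show that $\cC_r$ is
stable under extensions. There we use infinitesimal cycle classes as in
Green--Griffiths \cite{GG} and Bloch--Esnault--Kerz \cite{BEK}, a unit-root
local system which lowers the degree from $2r+1$ to $r$, and a semi-stable
degeneration. Section \ref{s4} proves a vanishing theorem which allows us to
lift torsion extensions, and section \ref{s5} concludes. We end with some
questions.

\section{Settings and first reductions}\label{s1}

\subsection{Limits of geometric representations}

Suppose that theorem \ref{main} is known over the completion of $K^{\rm nr}$,
and apply it to the restriction of $T$ to inertia. The scheme $X$ descends to
a finite unramified extension $K'/K$. By continuity so do the two lattices and
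the isomorphism with $T$, after enlarging $K'$. As $T$ is a quotient of
$\mathrm{Ind}_{K'}^KT$, the scheme $X$, viewed over $\O_K$, satisfies (ii).
\emph{So we assume from now on that $k=\bar\F_p$.} The case $r=0$ is then
trivial.

Let $F\subset K$ be the field of algebraic numbers in $K$ and $O=F\cap\O_K$.
This is a strictly henselian discrete valuation ring with completion $\O_K$;
fix a uniformizer $\varpi\in O$. A \emph{model of dimension $r$} is a
projective strictly semi-stable $O$-scheme of pure relative dimension $r$. We
use the following standard resolution, which does not change generic fibres
(see \cite{Ha}).
\begin{itemize}
\item[(R)] A product of two models becomes a model after blowing up components
of the special fibre. So does a projective scheme which is locally smooth over
$O[x_i,z,v]/(x_1\cdots x_a-\varpi,\,zv-\varpi^m)$, with $\{z=\varpi=0\}$
globally defined: blowing up this locus repeatedly reduces to $m=1$, which is
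the local picture of a product.
\end{itemize}
Let $I_r\subset\Z_p[[G_K]]$ be the ideal of elements that kill $H^r(X)$ for
all models $X$ of dimension $r$.

\begin{lemma}\label{ann}
A finite module is killed by $I_r$ if and only if it is a quotient of two
lattices in such an $H^r(X)$.
\end{lemma}

\begin{proof}
Let $\Lambda_X$ be the image of $\Z_p[[G_K]]$ in $\mathrm{End}\,H^r(X)$. Models
are stable under disjoint union. So by compactness a finite module killed by
$I_r$ is a quotient of some $\Lambda_X^m$, which embeds in a sum of copies of
$H^r(X)$. The converse is clear.
\end{proof}

\begin{deftn}
$\cC_r$ is the category of semi-stable representations with weights in $[0,r]$
that are killed by $I_r$.
\end{deftn}

We must prove that the last condition is automatic.

\begin{lemma}\label{basic}
The category $\cC_r$ is stable under sums, subquotients and
$V\mapsto V^\vee(-r)$. We have $\cC_a\otimes\cC_b\subset\cC_{a+b}$ and
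$\cC_r\subset\cC_{r+1}$. Every crystalline representation with weights in
$[0,1]$ lies in $\cC_1$.
\end{lemma}

\begin{proof}
Duals and tensor products are handled by lemma \ref{ann}, Poincar\'e duality,
the K\"unneth formula and (R). A crystalline lattice with weights in $[0,1]$
comes from a $p$-divisible group \cite{Ki}. Its $p^n$-torsion descends to $O$
and embeds in a projective abelian scheme, whose $H^1$ embeds in that of a
smooth curve by Bertini. In particular $\Q_p\in\cC_1$, so
$\cC_r\subset\cC_{r+1}$.
\end{proof}

Let $x\in I_r$, and let $\xi$ be an extension of $A$ by $B$, both killed by
$x$. Then $x$ acts on $\xi$ through a linear map $x(\xi):A\to B$. This map is
additive in $\xi$ and compatible with pull-back and push-out.

\subsection{Filtered modules}

Let $A,B$ be semi-stable and $\theta\in\Hom_K(D_{\rm dR}A,D_{\rm dR}B)$. Let
$\exp\theta$ be the extension of $A$ by $B$ whose $(\phi,N)$-module is
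$D_{\rm st}A\oplus D_{\rm st}B$ and whose filtration is the split one moved by
$1+\theta$. Up to sign this is the Bloch--Kato exponential, so $x(\exp\theta)$
is continuous in $\theta$. A semi-stable extension has this form exactly when
its $(\phi,N)$-module splits. We call $\theta$ \emph{horizontal} if
$\theta\in\Fil^{-1}$.

\begin{lemma}\label{family}
Let $D_z=(D,\phi,N_z,\Fil_z)$ be filtered $(\phi,N)$-modules with weights in
$[0,r]$, depending analytically on $z$ near $0\in\Z_p^d$, with $D_0$
admissible. Near $0$ there is a family of representations $V_z$ on which each
$x\in\Z_p[[G_K]]$ acts by a convergent power series in $z$, such that
$D_{\rm st}V_z=D_z$ whenever $D_z$ is admissible. The same holds for
first-order jets at $0$.
\end{lemma}

\begin{proof}
The exponential of $\log[\varpi^\flat]N_z$ identifies
$(B_{\rm st}^+\otimes D_z)^{\phi=p^r,N=0}$ with the fixed Banach space
$\mathbb X=(B_{\rm cris}^+\otimes D)^{\phi=p^r}$. We get actions of $G_K$ on
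$\mathbb X$ and equivariant maps
$\psi_z:\mathbb X\to(B_{\rm dR}^+\otimes D)/\Fil^r_z$. They are analytic in $z$
once the targets are identified by an analytic family of automorphisms of
$D_K$. When $D_z$ is admissible, $\psi_z$ is onto and its kernel is the $r$-th
twist of the associated representation \cite[\S5]{CN}. Choose a closed
complement of $\ker\psi_0$. For small $z$, the map $\psi_z$ is invertible on
it, with analytic inverse. So $\ker\psi_z$ is the graph of an analytic map on
$\ker\psi_0$, and we put $V_z=(\ker\psi_z)(-r)$. The construction commutes with
passing to jets.
\end{proof}

\section{The category of logarithmic gauges}\label{s2}

\subsection{Definitions and basic properties}

Put $W=W(k)$ and $\si=W[[u]]$, with $\phi(u)=u^p$. Since $k=\bar\F_p$, there is
a uniformizer $\pi$ whose Eisenstein polynomial $E$ satisfies $E(0)=p$. The
self-product of the Breuil--Kisin log prism is
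\[\cA=\si[[y]]\{y/E\}^\wedge,\qquad\phi(1+y)=(1+y)^p.\]
It is a complete Hopf algebroid over $\si$, with second unit $u\mapsto u(1+y)$.
By \cite[Theorem 5.0.18]{DL}, semi-stable lattices with weights in $[0,r]$
correspond to \emph{free $F$-crystals of height $\leq r$}. These are finite free
$\si$-modules $\fM$ with a coaction of $\cA$ and a compatible injection
$\phi^*\fM\subset\fM$ whose cokernel is killed by $E^r$. After inverting $u$,
\'etale $\phi$-modules with coaction correspond to all Galois representations,
and likewise modulo $p$ \cite[\S3]{DLMS}.

Let $\cB=\cA\otimes_{\si[[y]],\phi}\si[[y]]$. The Frobenius of $\cA$ is the
composite of a semi-linear map $\phi:\cA\to\cB$ and a linear map $\cB\to\cA$.
The ring $\cA$ is the prismatic cohomology of $\O_K$ relative to $\si[[y]]$, so
the following facts are known (\cite[\S15]{BS}, \cite[\S\S5.1--5.2]{BL},
\cite[\S2]{GMW}).
\begin{itemize}
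\item $\cA/E$ and $\cB/E$ are the completed divided power algebras over $\O_K$ on
$y/E$ and on $y$.
\item For the Nygaard filtration of $\cB$, the quotient $\Fil^n/E\Fil^{n-1}$ is the
$n$-th divided power ideal of $\cB/E$. Division by $E^n$ identifies
$\Fil^n/\Fil^{n+1}$ with the part of degree $\leq n$ of $\cA/E$.
\end{itemize}
Choose $y_n\in\Fil^n\cB$ lifting $y^n/n!$, with $y_0=1$, $y_1=y$, and $y_n$
killed by the counit for $n>0$. Then $(y_n)$ and $(y_n/E^n)$ are topological
$\si$-bases of $\cB$ and $\cA$. So $\cB\subset\cA$, and $\cB\cap E^j\cA$ has the
basis $E^{\max(j-n,0)}y_n$. As $\cB$ is topologically generated by $y$ and
$\phi(\cA)$, it is a sub-Hopf algebroid. These bases show that the Rees algebra
\[\Gamma=\bigoplus_{j\in\Z}(\cB\cap E^j\cA)\quad\text{over}\quad
R=\bigoplus_{j\in\Z}(\si\cap E^j\si)=\si[s,t]/(st-E)\]
is a graded Hopf algebroid. Here $\deg s=1$ and $\deg t=-1$. It is topologically
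free on the elements $Y_n$, where $Y_n$ is $y_n$ placed in degree $n$. Inverting
$t$ gives $\cB$; inverting $s$ and completing gives $\cA$.

Let $M=\bigoplus M_j$ be a graded $\Gamma$-comodule, finitely generated over $R$.
The limit $M_{-\infty}$ of the $M_j$ along $t$ is a $\cB$-comodule, and the limit
$M_\infty$ along $s$ is an $\cA$-comodule. We say that $M$ has \emph{weights
$\geq a$} if $t:M_j\to M_{j-1}$ is bijective for $j\leq a$, and \emph{weights
$\leq b$} if $s:M_j\to M_{j+1}$ is bijective for $j\geq b$.

\begin{deftn}
A \emph{gauge} is such an $M$ together with an isomorphism of $\cB$-comodules
$\phi^*M_\infty\simeq M_{-\infty}$. It is \emph{free} if it is free over $R$. We
write $\iota:M_j\to M_{-\infty}$ for the natural map and $\phi_j$ for the
composite $M_j\to M_\infty\xrightarrow{\phi}M_{-\infty}$.
\end{deftn}

By flatness, gauges form an abelian tensor category, and the \'etale
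$\phi$-module of $M_\infty$ gives an exact functor to Galois representations.
Free gauges give semi-stable lattices with the same weights. Conversely, an
$F$-crystal $\fM$ of height $\leq r$, free over $\si$ or over $\si/p$, defines a
\emph{saturated} gauge with weights in $[0,r]$:
\[M_j=\phi^*\fM\cap E^j\fM.\]
Indeed, if $m\in M_j$ has coaction $\sum m_n\otimes y_n$, then
$\sum E^nm_n\otimes(y_n/E^n)$ lies in $E^j\fM\otimes\cA$, so $m_n\in M_{j-n}$. A
map of $F$-crystals to $\fM$ extends to a map of gauges to $M$. Free gauges and
their reductions modulo $p$ are saturated, and lattices with weights in $[0,1]$
give free gauges.

Let $n=(n_\tau)_{\tau\in\Z/f}$ take values in $\{0,1\}$. The Breuil--Kisin module
with $\phi(f_\tau)=E^{n_\tau}f_{\tau+1}$ comes from a crystalline lattice with an
action of $W(\F_{p^f})$ \cite{Ki}. Taking tensor products over this ring, we get
for every $n$ with values in $[0,r]$ a free gauge $P(n)$ whose representation is
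in $\cC_r$. It has a basis $e_\tau=1\otimes f_\tau$ of degrees $n_\tau$, with
$\phi_{n_\tau}(e_\tau)=e_{\tau+1}$. Moreover:
\begin{equation}\label{triv}
\text{the coaction on $P(n)_\infty$ is trivial modulo $(p,u^e)$.}
\end{equation}
Indeed it multiplies $f_\tau$ by some $\gamma_\tau$, with
$\gamma_\tau^p\equiv(1+y)^{en_\tau}\gamma_{\tau+1}$ modulo $p$. In $\cA/(p,E)$ we
have $y=0$, and $\gamma_\tau^p=1$ because $\gamma_\tau-1$ has divided powers.

\subsection{Cohomology}

Let $\partial:M_j\to M_{j-1}$ be the coefficient of $Y_1$ in the coaction. It
induces operators $\partial$ on $M_{\pm\infty}$.

\begin{lemma}\label{two}
The comodule cohomology of $M$ in degree $j$ is computed by
$\partial:M_j\to M_{j-1}$, and similarly for $M_{\pm\infty}$. For
$\cA$-comodules $\fM$ there is a unique natural additive map
$\Phi:\fM\to\phi^*\fM$ with $\partial\phi=\Phi\partial$.
\end{lemma}

\begin{proof}
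Modulo the regular sequence $(u,s)$, the ring $\Gamma$ is the divided power
algebra over $k[t]$ on $Y=Y_1$, with coproduct $Y\otimes1+1\otimes Y+tY\otimes Y$.
There $\partial=(1+tY)\,d/dY$, which maps the augmentation ideal bijectively onto
the whole ring. By completeness the same holds on $\Gamma$. So on every cofree
comodule $\partial$ is onto, and its kernel is the module of invariants. The cobar
resolution gives the first assertion. As $\partial\phi$ kills invariants, $\Phi$
exists uniquely on cofree comodules. It then exists on all comodules, which are
kernels of maps between cofree ones.
\end{proof}

The cohomology $H^i(M)$ of a gauge is that of the fibre of $\iota-\phi$ between
the cobar complexes of $M$ in degree $0$ and of $M_{-\infty}$. It is computed by
\[C(M):\qquad M_0\longrightarrow M_{-\infty}\oplus M_{-1}\longrightarrow M_{-\infty},\]
with maps $m\mapsto(\iota m-\phi_0m,\partial m)$ and
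$(x,c)\mapsto\partial x-\iota c+\Phi c$. (See \cite{DZ} for related complexes.) The
functor $C$ is exact, and $H^1(P^\vee\otimes M)=\Ext^1(P,M)$ when $P$ is free.

The groups of lemma \ref{two} do not depend on the $y_n$, and we now normalize
these. Both $\cA/E$ and $\cA/u$ have a derivation at the counit, the \emph{linear
term}, which sends $y/E$ to $1$. For $\cA/E$ this is clear. For $\cA/u$ it comes
from the $\delta$-map $\cA\to W[\eps]$, $u\mapsto0$, $y\mapsto p\eps$, where
$\eps^2=0$ and $\phi(\eps)=p\eps$. Subtract from $y_n$, for $n\geq2$, a multiple of
$E^{n-1}y$. We can thus arrange that $y_n/E^n$ has no linear term modulo $u$, or
else that it has none modulo $E$. \emph{We make the first choice}, except in the
proof of lemma \ref{bounds}.

Write $N$ for $\partial$ modulo $u$. It commutes with $s$ and $t$, satisfies the
Leibniz rule on tensor products, and $N\phi_j=\phi_{j-1}N$. It is nilpotent modulo
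$p$, because $\cA/(p,u)$ is a divided power algebra with additive coproduct. For
$m$ in $M_{-\infty}$ and in $M_\infty$ respectively, we have
\begin{equation}\label{lead}
\partial(u^am)\equiv u^a(a+N)m\pmod{u^{a+1}},\qquad
\Phi(u^am)\equiv u^{pa}\phi(m)\pmod{u^{pa+1}}.
\end{equation}
The first congruence is the Leibniz rule. By naturality, the second reduces to the
case $a=0$ for cofree comodules killed by $u$. There $\partial$ is onto and
$\partial\phi\equiv\phi\partial$ modulo $u$.

\subsection{Two uniform bounds}

The next argument is a form of integral Sen theory; compare \cite{GL}. Let $\O_C$
be the ring of integers of the completion of $\bar K$.

\begin{lemma}\label{bounds}
For every $b\geq0$ there is an integer $c=c(K,b)$ such that:
\begin{itemize}
\item[(i)] $p^cM_{-\infty}\subset\partial M_{-\infty}+\iota M_{-1}$ for every
comodule $M$ with weights $\geq-b$;
\item[(ii)] for every semi-stable lattice $L$ with weights in $[-b,b]$ and every
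$n$, the cokernel of $(\O_C\otimes L)^{G_K}\to(\O_C\otimes L/p^n)^{G_K}$ is killed
by $p^c$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the second normalization on $M'=M/tM$. Modulo $t$, the second unit sends $s$ to
$s+\alpha Y$, where $\alpha=\pi E'(\pi)\neq0$. Hence $\partial s-s\partial=\alpha$.
Shift degrees so that $M'_i=0$ for $i<0$. On $M'_i$ we have
\[\prod_{l=1}^{i+1}(\partial s-l\alpha)=s^{i+1}\partial^{i+1}=0.\]
So $c_i=(i+1)!\,\alpha^{i+1}$ satisfies $c_iM'_i\subset\partial sM'_i$, and therefore
$c_iM'_{i+1}\subset\ker\partial+sM'_i$.

The first inclusion bounds the comodule $H^1$ of $M'$ in each degree. This group is
the cokernel of $t$ on the comodule $H^1$ of $M$. Composing at most $b$ such maps
gives (i).

For (ii), twist $L$ to have weights in $[0,2b]$, and take for $M$ its saturated gauge,
so that $M'_{2b}=\fM/E$. By the second inclusion, the kernels of $\partial$ in degrees
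$0,\dots,2b$ span $\fM/E$ up to a bounded power of $p$. Their sum is direct, as they
lie in distinct eigenspaces of $s\partial$. An element of $\ker\partial$ of degree $i$
is invariant under the coaction. So it gives a Galois equivariant map to
$\fM\otimes_\si\O_C$ from a fixed lattice in $C(-i)$. Finally $\fM\otimes_\si\O_C$
embeds in $L\otimes\O_C$ with uniformly bounded cokernel \cite[Theorem 3.2.2]{Li}. Thus
$L\otimes\O_C$ is a sum of modules $\O_C(-i)$, up to a bounded power of $p$. Tate's
bound on the torsion of $H^1(G_K,\O_C(i))$ concludes.
\end{proof}

\section{A construction of extensions}\label{s3}

The aim of this section is the following theorem. We assume $r\geq1$.

\begin{theo}\label{serre}
A semi-stable extension of two objects of $\cC_r$ lies in $\cC_r$.
\end{theo}

\subsection{Two preliminary lemmas}

Fix an ordinary elliptic curve $J$ over $O$ and its connected \'etale $\Z_p$-cover, with
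class $\eta\in H^1(J)$. Put $\Lambda=\Z_p[[\Z_p]]$. The completion of $\Lambda[1/p]$ at
the augmentation ideal is $\Q_p[[T]]$, where $T$ is the logarithm of a generator. Let
$\cL$ be the rank two local system $\Q_p[T]/T^2$ on $J$, an extension with class $\eta$.
We also write $\cL$ for the associated unit-root $F$-isocrystal. Since $\eta$ has weight
$0$, the image $\bar\eta\in H^1(J_K,\O)$ of its de Rham class is non-zero.

Let $S$ be a smooth projective complex variety mapping to $J$. By the $dd^c$-lemma
\cite{DGMS}, its cohomology with coefficients in $\mathbb C[T]/T^n$ is that of the complex
\begin{equation}\label{formal}
\big(H^*(S)[T]/T^n,\ T\eta\big),
\end{equation}
functorially in $S$ and $n$. This holds for any class $\eta\in H^1(J,\mathbb C)$, so it
applies to both realizations of $\cL$.

\begin{lemma}\label{unit}
If $S$ is a model of dimension $r$ with a map to $J$, then $I_r$ kills
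$H^r(S_{\bar K},\cL)$.
\end{lemma}

\begin{proof}
The induced $\Z/p^n$-covers $S_n$ are models. An element $x\in I_r$ acts
$\Lambda$-linearly on the finitely generated module $H=H^r(S_{\bar K},\Lambda)$, and $xH$
maps to zero in every $H^r(S_n)$. So $xH$ is torsion, and its image in
$\hat H=H\otimes\Q_p[[T]]$ lies in $T\hat H$. By \eqref{formal} the torsion of $\hat H$ is
killed by $T$, so it meets $T\hat H$ trivially. Hence $x\hat H=0$. By \eqref{formal}
again, $H^r(S_{\bar K},\cL)$ is the sum of the images of $\hat H$ and of $T\cdot H^r(S)$.
\end{proof}

For a smooth scheme over $F[\eps]$, where $\eps^2=0$, we take Chern classes in the
cohomology of $\Omega^\bullet_{-/F}/\eps$. For a constant scheme $Y_F[\eps]$, the class
$\ch_j$ thus lies in $H^j(Y_F,\Omega^j)\oplus H^j(Y_F,\Omega^{j-1})d\eps$.

\begin{lemma}\label{kth}
Let $Y$ be a model with an ample class $h$, and let $\gamma\in H^{r+1}(Y_F,\Omega^r)$
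satisfy $h\gamma=0$. There is a globally generated vector bundle $\cE$ on $Y[\eps]$ with
$\ch\cE=f(h)+m\gamma\,d\eps$, for some $f\in\Q[h]$ and some integer $m\neq0$.
\end{lemma}

\begin{proof}
The Chern character identifies $K_0(Y_F[\eps],\eps)$ with relative negative cyclic homology
over $\Q$. This is Goodwillie's theorem \cite{Go,CW}, together with Zariski descent
\cite{TT}. Since $F$ is algebraic over $\Q$, we may view $\eps\gamma$ as a relative
Hochschild class of degree $-1$. Its image under Connes' operator gives an element of
$K_0(Y_F[\eps],\eps)$ with Chern character $\pm\gamma\,d\eps$.

This element is a combination of classes $[\cF_\alpha]-[\cF_0]$, where $\cF_\alpha$ is the
deformation of a bundle $\cF$ along $\alpha\in\Ext^1(\cF,\cF)$. Scaling $\alpha$ scales the
$d\eps$-part of $\ch$. As $Y$ is regular, $\cF$ extends to a perfect complex on $Y$, and a
multiple of $\alpha$ extends too. We get a class in $K_0(Y[\eps])$ with Chern character
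$m\gamma\,d\eps$. After adding a sum of powers of the ample line bundle, it is the class of a
vector bundle. Twisting makes this bundle globally generated, and does not change the
$d\eps$-part because $h\gamma=0$.
\end{proof}

\subsection{Horizontal extensions}

\begin{prop}\label{hor}
Let $X_1,X_2$ be connected polarized models of dimension $r$. Let $A$ and $B$ be the primitive
parts of $H^r(X_1)$ and $H^r(X_2)$. Then $\exp\theta\in\cC_r$ for every horizontal $\theta$.
\end{prop}

\begin{proof}
Let $Y$ be a model of $X_1\times X_2\times J$ given by (R). It has dimension $2r+1$, and an ample
class which is generically a multiple of $h=h_1+h_2+h_J$. Let $\gamma=\gamma'\omega$, where
$\omega$ is a non-zero $1$-form on $J_F$ and
$\gamma'\in H^{r+1}((X_1\times X_2)_F,\Omega^{r-1})$ lies in the tensor product of the primitive
parts. Then $h\gamma=0$. Identify $B$ with $B^\vee(-r)$. On Hodge cohomology, the formula
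\begin{equation}\label{theta}
\langle\theta_\gamma(a),b\rangle=\int_Y\gamma\,a\,\bar\eta\,b
\end{equation}
defines an element $\theta_\gamma$ of $\Fil^{-1}/\Fil^0$. These elements are dense, because $F$ is
dense in $K$. So it suffices to show that $\exp\theta_\gamma\in\cC_r$.

\medskip\noindent\emph{Step 1: a degeneration.}
Take $\cE$ from lemma \ref{kth}, and write it as a quotient of a trivial bundle with kernel $\cS$,
where $\rk\cS>\rk\cE$. We get a map from $Y[\eps]$ to a Grassmannian $\mathrm{Gr}$. Its graph has
normal bundle $\cN=\cS^\vee\otimes\cE$, and $\ch\cN$ is a polynomial in $h$ plus the non-zero
multiple $m(\rk\cS\pm\rk\cE)$ of $\gamma\,d\eps$.

Identify $O[\eps]$ with $O[q]/q^2$, and blow up the graph in
$Y\times\mathrm{Gr}\times\mathrm{Spec}\,O[q]_{(\varpi,q)}$. The result is locally smooth over
\begin{equation}\label{chart}
O[q,x_i,z,v]/(x_1\cdots x_a-\varpi,\ zv-q^2).
\end{equation}
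The exceptional divisor $\Pi=\{z=0\}$ is the projective bundle over $Y[\eps]$ of an extension of $\O$
by $\cN$. It meets $\{v=0\}$ along $\mathbb P(\cN)$. Let $\ell$ be the very ample class given by
$-\Pi$ plus a large multiple of the ample class of $Y\times\mathrm{Gr}$.

Cut by $\rk\cN+r+1$ hypersurfaces of class $\ell$, transversal to the strata of the closed fibre. We
obtain a projective family $\cZ$ of relative dimension $r$, again with charts \eqref{chart}. Put
\[Z=\cZ\cap\{z=0\},\qquad Z'=\cZ\cap\{v=0\},\qquad\Delta=Z\cap Z'.\]
These are strictly semi-stable over $O[\eps]$, and $\Delta$ is a relative divisor in $Z$ and in $Z'$.
Let $Z_0$ and $\Delta_0$ be the generic fibres at $\eps=0$.

The push-forward to $Y[\eps]$ of $\ell^{\rk\cN+j}|_\Pi$ is a Segre class. At $\eps=0$ it is a multiple
of $h^j$. For $j=r+1$ it involves $\ch_{r+1}\cN$ with a non-zero coefficient. As $h\gamma=0$, the class
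of $Z$ pushes forward to
\begin{equation}\label{class}
m_1h^{r+1}+m_2\gamma\,d\eps,\qquad m_1\in\Q,\quad m_2\in\Q^\times.
\end{equation}

\medskip\noindent\emph{Step 2: lifting $A$ and $B$.}
By the Lefschetz theorem, $A$ and $B$ embed in $H^r(Z_0)$, while $H^{r-1}(Z_0)$ and $H^{r-2}(\Delta_0)$
are generated by $\ell$ and $H^*(Y)$. Let $a$ be in $A$ or in $B$. Primitivity gives
$a\eta h^{r+1}=0$ and $ah^{r+2}=0$ on $Y$. By Poincar\'e duality it follows that
\[a\eta=0\ \text{ on }Z_0,\qquad a|_{\Delta_0}=0.\]
So $a$ is a cocycle of \eqref{formal} for $Z_0$, and it restricts to zero on $\Delta_0$. Hence it lifts
to $H^r_c(Z_0\setminus\Delta_0,\cL)$. The same holds with $\cL^\vee$.

\medskip\noindent\emph{Step 3: passing to the limit.}
With the log structure given by $\varpi q=0$, the family $\cZ$ is log smooth of Cartier type. We apply
Hyodo--Kato theory over a log point of rank two (\cite[\S\S4--5]{HK}, \cite{Og}, \cite[\S1]{Be}). Consider
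the log crystalline cohomology of $(\cZ,\cL)$ over the divided power envelope of $W[u,q]\to\O_K/p$, where
$u\mapsto\varpi$ and $q\mapsto0$. Up to isogeny, it has a unique $\phi$-equivariant trivialization.

In degree $r$ we get a $\phi$-module $D$ with two monodromy operators $N_1,N_2$. We also get an
identification of $D_K$ with the relative log de Rham cohomology over a small disc around $q=0$. Let
$\Fil(q)$ be the resulting Hodge filtration. The substitution $q\mapsto u^a$ respects Frobenius and log
structures. So the comparison theorem with coefficients (\cite{Fa}, \cite[Theorem 1.1]{DDY}) gives, for
large $a$,
\[D_{\rm st}H^r(\cZ_{q=\varpi^a},\cL)=\big(D,\ N_1+aN_2,\ \Fil(\varpi^a)\big).\]
By (R) and lemma \ref{unit}, these representations are killed by $I_r$.

Now work modulo $q^2$. Every cohomology group below is trivialized in the same way. We view it as a filtered
module over $\Q_p[\eps]$ with constant $\phi$ and $N=N_1$; only its filtration depends on $\eps$. The
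divisors $Z,Z'$ belong to the log structure, and so define crystals of ideals. We get an exact sequence and
two maps
\[0\to\O_{Z'}(-\Delta)\to\O_\cZ/q^2\to\O_Z\to0,\qquad\O_Z(-\Delta)\to\O_\cZ/q^2\to\O_Z .\]
On a local lifting of $\cZ$, the locus $z=0$ is a lifting of $(Z,\Delta)$, and log differentials restrict to
$\Omega_Z(\log\Delta)$; the same holds for $Z'$. So these maps are compatible with $\phi$, $N$ and the
filtrations. In particular the natural map
\[M_c=H^r_c(Z\setminus\Delta,\cL)\longrightarrow M=H^r(Z,\cL)\longrightarrow M_o=H^r(Z\setminus\Delta,\cL)\]
factors through $D[\eps]=(D\otimes\Q_p[\eps],N_1,\Fil(\eps))$.

All these modules are admissible. To see this, call a complex good if its Hodge spectral sequence degenerates
and its cohomology is admissible. Maps of admissible modules are strict, so if two terms of a triangle are good,
the third is good. The complexes of $Z,Z',\Delta$ at $\eps=0$ are good by \cite{Ts}. All the others are obtained
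from them by the filtrations by $\eps$ and $T$, restriction to $\Delta$, residue along $\Delta$, and the sequence
above. Degeneration at $q=0$ also shows that $\Fil(q)$ is a filtration by sub-bundles near $0$, compatible with
base change.

Choose $d\geq1$ with $\varpi^{ed}=p^dw$ and $w\in1+p\O_K$. Apply lemma \ref{family} to the family
\[\big(D,\ N_1+edmN_2,\ \Fil(\sigma w^m)\big),\qquad(m,\sigma)\in\Z_p^2.\]
An element $x\in I_r$ acts by a series $G=\sum G_i(m)\sigma^i$. It vanishes at $(m,p^{dm})$ for all large integers
$m$ that are $p$-adically small. Suppose $G\neq0$, and let $i$ be minimal with $G_i\neq0$. Divide by $\sigma^i$, and
let $m$ tend to infinity while converging $p$-adically to a given small $m_0$. We find $G_i(m_0)=0$ for all such
$m_0$, a contradiction. So $G=0$. Taking the jet in $\sigma$ at the origin, we see that \emph{$I_r$ kills the
representation attached to $D[\eps]$}.

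\medskip\noindent\emph{Step 4: the extension.}
We now identify admissible modules with representations. There is an exact sequence
\[H^{r-1}(Z)\xrightarrow{\eta}H^r(Z)\xrightarrow{T}M\to H^r(Z)\xrightarrow{\eta}H^{r+1}(Z).\]
By step 2, $A[\eps]$ lies in the kernel of the last map. Pairing with $B$ gives a surjection $H^r(Z)\to B[\eps]$
which kills the image of the first map. Pulling back and pushing out, we get an extension $\xi$ of $A[\eps]$ by
$B[\eps]$.

Let $x\in I_r$ and $a\in A[\eps]$, and lift $a$ to an element $\tilde a\in M$ coming from $M_c$. Then $x\tilde a$ lies
in $T\cdot H^r(Z)$, and it dies in $M_o$ by step 3. An element $Tw$ that dies in $M_o$ pairs to zero with the compactly
supported lifts of $B$, so $w$ maps to zero in $B[\eps]$. These assertions about lifts and kernels concern constant
$\phi$-modules, so it is enough to have checked them at $\eps=0$. Hence $x(\xi)=0$.

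The filtration of $\xi$ is that of its constant part $\xi_0[\eps]$ moved by $1+\eps\theta$, for some $\theta$. So
$x(\xi)=x(\xi_0)+\eps\,x(\exp\theta)$, and $\exp\theta\in\cC_r$.

\medskip\noindent\emph{Step 5: computation of $\theta$.}
The trivialization is flat for the Gauss--Manin connection. So $\theta$ is horizontal and is induced by the
Kodaira--Spencer map. Put $\cF^i=\Omega^i_{Z/K}/\eps$, an extension of $\Omega^i_{Z_0}$ by $\Omega^{i-1}_{Z_0}d\eps$. The
Kodaira--Spencer map is the connecting map of this extension tensored with $\cL$.

A class $a\in H^{r-i}(Z_0,\Omega^i)$ coming from $A$ lifts to $\Omega^i\otimes\cL$. It also lifts to $\cF^i$, by pull-back
from $X_1$. So it lifts to their fibre product over $\Omega^i$, which is $(\cF^i\otimes\cL)/\Omega^{i-1}Td\eps$. Let
$w\in H^{r-i+1}(Z_0,\Omega^{i-1})$ be the boundary of this lift. Projecting to the two factors, we find up to sign that
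$\theta(a)$ is represented by $Tw$, and that $w\,d\eps=a\bar\eta$ in $H^{r-i+1}(\cF^i)$. By \eqref{class},
\[\langle\theta(a),b\rangle\,d\eps=\pm\int_Za\,\bar\eta\,b=\pm m_2\Big(\int_Y\gamma\,a\,\bar\eta\,b\Big)d\eps.\]
We may take $\gamma'$ in a single K\"unneth bidegree, since $\exp$ is additive. Then $\theta=\pm m_2\theta_\gamma$, which
ends the proof.
\end{proof}

\subsection{Consequences}

\begin{prop}\label{allexp}
For all $A,B\in\cC_r$ and all $\theta$, we have $\exp\theta\in\cC_r$.
\end{prop}

\begin{proof}
\emph{Horizontal $\theta$, geometric $A$ and $B$.} The conclusion of proposition \ref{hor} passes to sums. It passes to
subquotients of $A$ and $B$, because horizontal maps lift and extend by strictness. Now $H^r(X)$ is the sum of its primitive
part and of $H^{r-2}(X)(-1)$. The latter is a subquotient of $H^{r-2}(X')\otimes H^1(J)^{\otimes2}$, where $X'$ is a general
linear section of codimension $2$. By induction on $r$, every $H^r(X)$ is a subquotient of a sum of primitive parts. So the
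conclusion holds whenever $A$ and $B$ are subquotients of some $H^r(X)$.

\emph{Horizontal $\theta$, any $A$ and $B$.} Choose lattices $L_A,L_B$ and put $L=\Hom(L_A,L_B)$. The sequence
$0\to\Q_p\to\Fil^{-1}B_{\rm cris}^{\phi=1}\to C(-1)\to0$ has an integral form, which is an extension of $p\O_C(-1)$ by $\Z_p$.
After scaling, $\theta$ is an invariant of $p\O_C(-1)\otimes L$, and $\exp\theta$ is its boundary $\delta(\theta)$. The map
$\delta$ also makes sense for torsion modules, functorially.

Fix $n$. By lemma \ref{ann} there are lattices $L'_A,L'_B$ as in the first case, a surjection $L'_A\to L_A/p^n$ and an injection
$L_B/p^n\to L'_B/p^n$. Put $L'=\Hom(L'_A,L'_B)$. By lemma \ref{bounds}(ii), the image of $p^c\theta$ in
$p\O_C(-1)\otimes L'/p^n$ lifts to an invariant $\theta'$, with $c$ independent of $n$. For $x\in I_r$, the first case gives
$x(\delta\theta')=0$. Hence $p^cx(\delta\theta)\equiv0$ modulo $p^n$. As $n$ is arbitrary, $x(\delta\theta)=0$.

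\emph{Any $\theta$.} We take commutators, as in the Chow--Rashevskii theorem. Suppose the result known for $\Fil^{-g}$, with
$g\geq1$, and let $\theta\in\Fil^{-g-1}$. By additivity we may assume $\theta=\beta\alpha$, where $\alpha\in\Fil^{-1}$ maps $A$ to
some $A'=\Q_p(-i)$ with $0\leq i\leq r$, and $\beta\in\Fil^{-g}$ maps $A'$ to $B$. By induction, $\cC_r$ contains the extension of
$A$ by $\exp\beta$ defined by $(1+\beta)\alpha$. It also contains the extension of $\exp\alpha$ by $B$ defined by
$\beta(1-\alpha)$. Both have $(\phi,N)$-module $D_{\rm st}(A\oplus A'\oplus B)$. Their filtrations are the split one moved by
\[1+\alpha+\beta+\beta\alpha\qquad\text{and}\qquad1+\alpha+\beta.\]
As extensions of $A$ by $\exp\beta$, they differ by the push-out of $\exp\theta$ along the injection $B\to\exp\beta$. So
$x(\exp\theta)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{serre}]
We first build an exact functor $D\mapsto D^\natural$, from $(\phi,N)$-modules with slopes in $[0,r]$ to $\cC_r$, with a natural
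split injection $D\to D_{\rm st}D^\natural$.

If the slopes of $D$ are integers, filter it by the sums of the parts of slope $\geq i$. We get an admissible module
$D^{\rm ord}$. It is a sum of objects $\mathrm{Sym}^m(V_0)(-i)$, where $V_0$ is a non-crystalline extension of $\Q_p(-1)$ by
$\Q_p$. We have $V_0\in\cC_1$, since its class is a combination of a crystalline class and of the class of a Tate curve defined
over $F$. So $D^{\rm ord}\in\cC_b$ if the slopes lie in $[0,b]$.

In general write $D=\bigoplus_{0\leq\lambda<1}D_\lambda$, where $D_\lambda$ has slopes in $\lambda+\Z$. Choose a non-zero
crystalline $G_\lambda\in\cC_1$ of slope $\lambda$, with $G_0=\Q_p$, and put
\[D^\natural=\bigoplus_\lambda G_\lambda\otimes\big(D_{\rm st}(G_\lambda)^\vee\otimes D_\lambda\big)^{\rm ord}.\]
For $\lambda>0$ the second factor is in $\cC_{r-1}$, so $D^\natural\in\cC_r$.

Now let $V$ be a semi-stable extension of $A$ by $B$. Push its $(\phi,N)$-module out along $D_{\rm st}B\to D_{\rm st}B^\natural$,
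and choose a compatible filtration. This gives an extension $V_1$ of $A$ by $B^\natural$. Its push-out along
$B^\natural\subset V^\natural$ splits as a $(\phi,N)$-module. So this push-out lies in $\cC_r$ by proposition \ref{allexp}, and
$V_1\in\cC_r$. The pull-back of $V$ along $V_1\to A$ also splits as a $(\phi,N)$-module, because $D_{\rm st}B$ is a direct factor of
$D_{\rm st}B^\natural$. So it lies in $\cC_r$, and it surjects onto $V$.
\end{proof}

\section{A vanishing theorem}\label{s4}

Let $\cP_r$ be the category of free gauges with weights in $[0,r]$ whose representation is in $\cC_r$. It contains the $P(n)$. It is
stable under $P\mapsto P^\vee(-r)$, under kernels of surjections and, by theorem \ref{serre}, under extensions.

Fix $P_0\in\cP_r$. Form the simultaneous extension of $P_0$ along all classes in $\Ext^1(P,P_0)$ with $P\in\cP_r$, and repeat this
countably often. We get a filtered union $U\supset P_0$ of objects of $\cP_r$, the \emph{stages}, with successive quotients in
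$\cP_r$, such that
\begin{equation}\label{inj}
H^1(P^\vee\otimes U)=0\quad\text{for all }P\in\cP_r.
\end{equation}
Here all groups attached to $U$ are direct limits over the stages.

\begin{theo}\label{vanish}
For every gauge $M$ with weights $\geq-r$, we have $H^2(U\otimes M)=0$.
\end{theo}

Put $D=U_{-\infty}/u$ and $\phi=\phi_0$. Then $U_j/u$ is identified with $F^j=\{x\in D:\phi x\in p^jD\}$, and $\phi_j=p^{-j}\phi$. Put
$C_j=\phi_j(F^j)$. We shall prove by induction, for $0\leq j\leq r-1$, the property
\[(\mathrm S_j):\qquad F^i\subset NF^{i+1}+F^{i+1}+pD\quad\text{for }0\leq i<j.\]
It is empty for $j=0$, and it implies $D=ND+F^j+pD$.

\subsection{Terms divisible by $u$}

\begin{lemma}\label{upart}
Let $M$ have weights $\geq-r$, put $H=U\otimes M$, and let $a_0\geq1$.
\begin{itemize}
\item[(i)] The group $H^2(u^{a_0}C(H))$ is killed by a power of $p$, and $u^aH_{-\infty}$ maps to zero in it for large $a$.
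\item[(ii)] It vanishes if $(\mathrm S_j)$ holds and $M$ has weights $\geq-j-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a\geq a_0$. For $c\in u^aH_{-1}$, the element $\iota c$ is equivalent in $H^2$ to $\Phi c\in u^{pa}H_{-\infty}$. Apply lemma
\ref{bounds}(i) to $u^aH$, and note that $E^rH_{-\infty}\subset\iota H_{-1}$. We find a power $p^\nu$ such that each element of
$(p^\nu,E^r)u^aH_{-\infty}$ is equivalent to an element of $u^{pa}H_{-\infty}$, inside the same stage. The ideal $(p^\nu,E^r)$ contains some
$u^d$. Once $pa>a+d$, the process can be iterated and converges $u$-adically. This proves (i).

For (ii) it now suffices to show that each element of $u^aH_{-\infty}$ is equivalent to one of $(p,u)u^aH_{-\infty}$. Consider
$u^ax\otimes m$, with $x\in F^i$ and $m\in M_{-\infty}=M_{-j-1}$. If $i\geq j$, it comes from $u^aH_{-1}$ and we are done. If $i<j$, write
$x\equiv Nx'$ modulo $F^{i+1}+pD$, with $x'\in F^{i+1}$. By \eqref{lead}, subtracting $\partial(u^ax'\otimes m)$ replaces $i$ by $i+1$.
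\end{proof}

For any periodic sequence of integers $n$, let $H^0(n)$ and $H^1(n)$ be the kernel and cokernel of
\[d:\bigoplus_\tau F^{n_\tau}\to\bigoplus_\tau D,\qquad(dx)_{\tau+1}=x_{\tau+1}-\phi_{n_\tau}(x_\tau).\]
The complex $C(P(n)^\vee\otimes U)/u$ is the fibre of $N$ between these two-term complexes for $n$ and for $n-1$.

\begin{lemma}\label{special}
Assume $(\mathrm S_j)$, with $j\leq r-1$.
\begin{itemize}
\item[(i)] If $0\leq n\leq j+1$, then $N:H^0(n)\to H^0(n-1)$ is onto and $N:H^1(n)\to H^1(n-1)$ is injective.
\item[(ii)] If $n$ takes values in $\{i,i+1\}$ with $i\leq j$, then $H^1(n)=0$. In particular $D=F^{i+1}+C_i$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{inj} and lemma \ref{upart}(ii), the complex $C(P(n)^\vee\otimes U)/u$ has no $H^1$. This is (i). If $n\leq0$, then $H^1(n)=0$ by Lang's
theorem, as $k$ is algebraically closed. So (ii) follows from (i); for its last assertion take $n=(i,i+1)$.
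\end{proof}

The next lemma gains one weight over lemma \ref{upart}(ii).

\begin{lemma}\label{gain}
Assume $(\mathrm S_j)$, with $j\leq r-2$. If $1\leq n\leq j+2$ and $x\in H^0(n-1)$, then $x_\tau\in NF^{n_\tau}$ for all $\tau$.
\end{lemma}

\begin{proof}
Put $H=P(n)^\vee\otimes U$. We claim that
\begin{equation}\label{claim}
uH_{-\infty}\subset\partial H_{-\infty}+(\iota-\Phi)(uH_{-1}).
\end{equation}
Granting this, the cocycle $(0,x)$ of $C(H)/u$ yields a cocycle of $C(H)$ whose second component lifts $x$. By \eqref{inj} this component lies in
$\partial H_0$, and the lemma follows.

By lemma \ref{upart}(i), it is enough to prove \eqref{claim} for $z=u^ay\otimes e_\tau^\vee$ modulo $u^{a+1}H_{-\infty}+puH_{-\infty}$, where
$a\geq1$ and $y\in D$. If $p\nmid a$, this follows from the invertibility of $a+N$. So let $a=pm$. The case $y\in ND$ follows from \eqref{lead}. If
$y\in F^{j+1}$, then $z$ comes from $u^aH_{-1}$ and we are done as well.

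Suppose $e=1$. By $(\mathrm S_j)$ we may assume $y\in F^j$. As $u\equiv E$ modulo $p$, we may replace $z$ by
$\iota(u^{a-1}sy\otimes e_\tau^\vee)$. This is equivalent to a multiple of $u^{p(a-1)}$, and $p(a-1)>a$.

Suppose $e\geq2$. By lemma \ref{special}(ii) we may assume $y=\phi_j(w)$ with $w\in U_j$. Regard $w$ as an element of degree $-1$ of
$H'=P(j+1)^\vee\otimes U$, where $j+1$ denotes the constant sequence. As $1+N$ is invertible, some cochain $(ux',uw)$ has its coboundary in
$u^2H'_{-\infty}$. Lemma \ref{upart}(ii), with $a_0=2$, corrects it to a cocycle. By \eqref{inj} there is $b\in H'_0$ with
$\partial b\equiv uw$ modulo $u^2$.

Let $b'$ and $w'$ be the images of $b$ and $w$ in $U_\infty\otimes f_\tau^\vee\subset H_\infty$. Since $N=0$ on the $P(n)$, we have
$\partial b'\in uH_\infty$. By \eqref{triv}, the coactions on $P(n)_\infty$ and $P(j+1)_\infty$ are trivial modulo $(p,u^2)$. So is the coaction on the
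line $u^{m-1}\si$. Therefore
\[\partial(u^{m-1}b')\in u^mw'+u^{m+1}H_\infty+puH_\infty.\]
Apply $\Phi$ and use \eqref{lead}. We get $\partial\phi(u^{m-1}b')\equiv z$, as required.
\end{proof}

\subsection{Surjectivity of the monodromy}

\begin{prop}
The property $(\mathrm S_{r-1})$ holds.
\end{prop}

\begin{proof}
Assume $(\mathrm S_j)$, with $j\leq r-2$. Let $\Sigma\subset F^j$ be the $W$-span of the components $x_\tau$, where $x\in H^0(n)$, $0\leq n\leq j+1$ and
$n_\tau=j$. By lemma \ref{gain}, $\Sigma\subset NF^{j+1}$. So it suffices to show that $F^j\subset\Sigma+F^{j+1}+pD$.

We first check that
\begin{equation}\label{span}
\phi^2(D)\subset N^j(\Sigma\cap C_j)+pD.
\end{equation}
By the Fitting decomposition, $D$ is spanned by $\phi$-fixed vectors and by vectors $b$ with $\phi^fb\in pD$ for some $f\geq3$. A fixed vector lies in $H^0(0)$.
By lemma \ref{special}(i) it lifts along $N^j$ to $H^0(j)\subset\Sigma\cap C_j$.

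In the second case take $n=(0,\dots,0,1)$, indexed by $0,\dots,f-1$. Since $H^1(n)=0$, there is $z\in F^1$ with $z-\phi^fz/p=b-\phi^fb/p$. Then
\[x_\tau=\phi^{\tau+1}(b-z)\quad(0\leq\tau<f-1),\qquad x_{f-1}=p(b-z)\]
defines an element of $H^0(n)$, with $x_1\equiv\phi^2b$ modulo $p$. Lift it along $N^j$ to $y\in H^0(n+j)$. Then $y_1=\phi_j(y_0)$ lies in $\Sigma\cap C_j$. This
proves \eqref{span}.

Now let $x\in F^j$. Use $D=F^{j+1}+C_j$ twice. After changing $x$ by an element of $F^{j+1}$, we get $x\equiv\phi_j\phi_j(b')$ modulo $p$, where $b'$ and
$\phi_j(b')$ lie in $F^j$. So $N^jx\equiv\phi^2N^jb'$. By \eqref{span} we may subtract an element of $\Sigma\cap C_j$ and assume
\[x\equiv\phi_j(b)\pmod p\ \text{ with }b\in F^j,\qquad N^jx\in pD.\]
If $j=0$, we are done.

Let $j\geq1$. Since $D=F^j+C_{j-1}$, there is $w\in F^{j-1}$ such that $x'=\phi_j(x+pw)$ lies in $F^j$. Take $n=(j+1,j,j-1)$ and $v=(pb,\,x+pw,\,x')$. Then
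$dv=p\beta$ for some $\beta\in D^3$. We have $\phi N^jb\in pD$, so $N^jb\in F^1$. Also $N^j(x+pw)$ and $N^jx'=\phi N^j(x+pw)$ lie in $pD$. So $N^jv$ is divisible by $p$
in $F^1\oplus D\oplus D$, and $N^j\beta$ vanishes in $H^1(n-j)$. By lemma \ref{special}(i), $\beta=dv'$ for some $v'$. Then $v-pv'\in H^0(n)$, and its middle component
is congruent to $x$ modulo $p$.
\end{proof}

\begin{proof}[Proof of theorem \ref{vanish}]
By lemma \ref{upart}(ii) it remains to show that $G=H^2(C(U\otimes M)/u)$ vanishes.

By Dieudonn\'e--Manin, the dual of the isocrystal $(M_{-\infty}/u)[1/p]$ is a sum of cyclic isocrystals attached to sequences $n\leq r$ which take at most two
consecutive values. Up to a fixed power of $p$, the group $G$ is therefore a quotient of a finite sum of groups $H^1(n-1)$. These vanish by lemma \ref{special}(ii). So $G$
is killed by a power of $p$, and it suffices to prove $G/p=0$.

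The group $G/p$ depends only on the graded module $M/(p,u)$ with its operators $N$ and $\phi_j$, and is right exact in it. Filtering by the kernels of the powers of $N$, we
may assume that $N=0$ on $M/(p,u)$. Let $\psi$ be the semi-linear operator $\phi_{-r}$ on its part of degree $-r$, which is also its part of degree $-\infty$. In $G/p$ we
have $Nx\otimes m=0$, and
\[x\otimes m=\phi_{r-1}(x)\otimes\psi(m)\qquad\text{for }x\in F^{r-1}.\]
As $D=ND+F^{r-1}+pD$, the image of $D\otimes m$ is contained in that of $D\otimes\psi(m)$. So it is zero if $\psi$ is nilpotent on $m$. If $\psi(m)=m$, it is zero because
$H^1(r-1)=0$. Such vectors $m$ span.
\end{proof}

\section{Proof of the main theorem}\label{s5}

Let $\cQ_r$ be the category of gauges with weights in $[0,r]$ that are quotients of objects of $\cP_r$.

\begin{prop}\label{ext}
The category $\cQ_r$ is stable under extensions.
\end{prop}

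\begin{proof}
Let $M$ be an extension of $M''$ by $M'=P_1/M_1$, with $P_1\in\cP_r$. Pull it back along a surjection $P\to M''$ with $P\in\cP_r$. The obstruction to lifting the resulting
class to $\Ext^1(P,P_1)$ lies in $H^2(P^\vee\otimes M_1)$. Apply theorem \ref{vanish} to $P_0=P^\vee(-r)$ and $M_1(r)$, and dualize. We see that the obstruction dies on some
$P'\in\cP_r$ surjecting onto $P$. The lifted extension of $P'$ by $P_1$ is in $\cP_r$ and surjects onto $M$.
\end{proof}

\subsection{Changing the filtration}

A torsion gauge need not be saturated, so we also need certain kernels. For $0<j<r$, let $\delta_j$ be the gauge $k$ placed in degree $j$. A gauge concentrated in degree $j$ has
trivial coaction, for reasons of degree. So it is a quotient of a sum of copies of $P(j)$, and lies in $\cQ_r$.

For a periodic sequence $n\geq0$, let $\fM(n)$ be the module over $\si/p$ with $\phi(f_\tau)=u^{n_\tau}f_{\tau+1}$, as in \cite[\S3.6]{CL}. Its tame character extends uniquely to
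$G_K$. If $n\leq e$, it is a quotient of a free module of height $\leq1$ \cite[\S2.3]{Ki}. The resulting finite flat action of $G_K$ is $\F_{p^f}$-linear by
\cite[Theorem 3]{CL}, so it is given by that character. Thus $\fM(n)$ is then a quotient, as an $F$-crystal, of an object of $\cP_1$.

\begin{lemma}\label{delta}
Some map in $\cP_2$ has a cokernel which is non-zero and concentrated in degree $1$.
\end{lemma}

\begin{proof}
\emph{The case $e\geq2$.} Cover $\fM(1)$ and $\fM(e-1)$ by $P,P'\in\cP_1$. We get a map from $P\otimes P'$ to the saturated gauge of $\fM(e)$, which is $P(1)/p$. It is onto in all
degrees except $1$. In degree $1$ its image is divisible by $u$, because $P_1$ and $P'_1$ map into $u^{e-1}\phi^*\fM(1)$ and $u\phi^*\fM(e-1)$. Let $Q$ be its cokernel. The kernel of
$P(1)\to Q$ is an extension of a quotient of $P\otimes P'$ by $pP(1)$. It lies in $\cQ_2$ by proposition \ref{ext}, so $Q$ is the cokernel of a map in $\cP_2$.

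\emph{The case $e=1$.} We first find $V\in\cC_2$ with weights $0$ and $2$ only, and a lattice $L\subset V$ with a quotient $\F_p(-1)$. (For this phenomenon, compare \cite{CS}.) We follow
Ash and Stevens \cite{AS}. Take a dihedral newform of weight one whose level and whose Galois image have order prime to $p$, and let $\bar\rho$ be its reduction. By means of the theta
operator, $\bar\rho(1)$ occurs in weight $p+2$. So it occurs in $H^1(\Gamma(N),\mathrm{Sym}^p\bar\F_p^2)$ for some $N\geq3$ prime to $p$. Now $\mathrm{Sym}^p$ is a quotient of
$\mathrm{Sym}^1\otimes\mathrm{Sym}^{p-1}$, and $\mathrm{Sym}^{p-1}$ is a quotient of the permutation module on $\mathbb P^1(\F_p)$. As $\bar\rho$ is irreducible, $\bar\rho(1)$ comes from a
cusp form of weight $3$ on $\Gamma(N)\cap\Gamma_0(p)$.

Let $V$ be the dual of its $p$-adic representation. It is a subquotient of the $H^2$ of the elliptic modular surface of this level. This surface has a model by \cite{DR}: the base curve is
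strictly semi-stable, the fibration is smooth away from the cusps, and near the cusps its minimal regular model is smooth over $O$. Since $\bar\rho$ is unramified at $p$, the representation $V$
has the required properties.

Let $M$ be the saturated gauge of $L$, with $F$-crystal $\fM$. As $p\geq3$, the \'etale $\phi$-module of $\F_p(-1)$ has only one lattice of height $\leq2$. So there is a map $M\to P(1)/p$ which is
onto in all degrees except possibly $1$. If $M$ is free, it is generated in degrees $0$ and $2$. The map is then not onto in degree $1$, and we conclude as in the first case.

Suppose that $M$ is not free. The sequence $(t,s)$ is regular on $M$, and $R$ is regular of dimension $3$ at $(u,s,t)$. So $M$ has projective dimension $1$, and $Q=\Ext^1_R(M,R)$ is non-zero. By
local duality, $Q_{-j}$ is dual to the $u$-power torsion of
\[H^2_{(s,t)}(M)_j=\fM[1/E]\big/(\phi^*\fM+E^j\fM).\]
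For $j\neq1$ the denominator is $\phi^*\fM$ or $E^j\fM$, and there is no such torsion. So $Q$ is concentrated in degree $-1$.

We now use Serre's construction. Choose a surjection $P_0^\vee\to Q$, with $P_0=P(1)^m$. It defines an extension of graded $R$-modules of $M$ by $P_0$, whose class is invariant under $\Gamma$. So we can
lift the descent isomorphism to this extension. We can also lift the Frobenius isomorphism, since $M_{\pm\infty}$ are free. The failure of these lifts to satisfy the cocycle and compatibility conditions is a
$2$-cocycle. Its class in $H^2(M^\vee\otimes P_0)$ is the obstruction to a structure of gauge.

By theorem \ref{vanish} with $r=2$, this class dies after pushing out to a stage $P_1\supset P_0$. We obtain an extension of gauges $0\to P_1\to P\to M\to0$ and an exact sequence
\[P^\vee\to P_1^\vee\to Q\to\Ext^1_R(P,R)\to0.\]
The middle map is onto, so $P$ is free. By theorem \ref{serre}, $P\in\cP_2$. The cokernel of $P^\vee(-2)\to P_1^\vee(-2)$ is $Q(-2)$, which is concentrated in degree $1$.
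\end{proof}

\begin{lemma}\label{kernel}
If $M\in\cQ_r$ and $0<j<r$, the kernel of a surjection $M\to\delta_j$ lies in $\cQ_r$.
\end{lemma}

\begin{proof}
The cokernel in lemma \ref{delta} surjects onto $\delta_1$, with a kernel concentrated in degree $1$. Use proposition \ref{ext} and tensor with $P(j-1)$. We get $\delta_j=P_0/M_0$, with $P_0\in\cP_r$ and
$M_0\in\cQ_r$. The fibre product $M\times_{\delta_j}P_0$ is an extension of $M$ by $M_0$, so it is a quotient of some $P\in\cP_r$. The map $P\to P_0$ is onto. Its kernel lies in $\cP_r$ and surjects onto the
kernel of $M\to\delta_j$.
\end{proof}

\subsection{End of the proof}

Let $L$ be a semi-stable lattice with weights in $[0,r]$. As $k=\bar\F_p$, the irreducible representations of $G_K$ over $\bar\F_p$ are characters. Replacing $L$ by $L\otimes W(\F_{p^f})$, we may assume that $L/p$
has a filtration whose graded pieces are $\F_{p^f}$-lines. Let $M$ be the saturated gauge of $L$. Each $M_j/p$ is a lattice in the \'etale $\phi$-module of $L/p$. Intersecting with the steps of the filtration, we
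filter $M/p$ by subgauges.

Let $S$ be a graded piece. It has weights in $[0,r]$, and $S_\infty$ has rank one over $\F_{p^f}\otimes\si/p$. So $S_\infty\simeq\fM(n)$ with $0\leq n\leq er$. Let $S'\supset S$ be the saturated gauge of $\fM(n)$.
Write $n$ as a sum of $r$ sequences with values in $[0,e]$. Cover the corresponding modules by objects of $\cP_1$, and take their tensor product. We get a map $P\to S'$ with $P\in\cP_r$, which is onto on $F$-crystals.

The cokernel of this map and the quotient $S'/S$ are killed by $p$ and concentrated in degrees $1,\dots,r-1$. So they are successive extensions of gauges $\delta_j$. Proposition \ref{ext} gives $S'\in\cQ_r$, and lemma
\ref{kernel} then gives $S\in\cQ_r$. By proposition \ref{ext} again, $M/p^m\in\cQ_r$ for all $m$. Hence $L/p^m$ is a quotient of a lattice in an object of $\cC_r$, and $I_r$ kills $L$. Theorem \ref{main} follows from
lemma \ref{ann}.\qed

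\section{Perspectives and questions}

Even when $T$ is torsion crystalline, the proof only gives a scheme $X$ with semi-stable reduction. The reason is that the bundle of lemma \ref{kth} need not deform beyond first order, and we get around this by a
degeneration. So the following question is left open for $r\geq2$.

\begin{question}
Is every torsion crystalline representation with weights in $[0,r]$ a quotient of two lattices in the $H^r$ of a smooth projective $\O_K$-scheme?
\end{question}

The proof passes to several limits and gives no control on the size of $X$.

\begin{question}
How do the Betti numbers of $X$ have to grow with the length of $T$?
\end{question}

\begin{question}
Does theorem \ref{main} hold for $p=2$, and for an arbitrary perfect residue field if one drops the requirement that $X$ have algebraic coefficients?
\end{question}

\end{document}
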